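\documentclass[11pt]{article}

\usepackage{amsmath,amsfonts,amsthm,amssymb,mathtools,esint}
\usepackage[hidelinks]{hyperref}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{rem}[theo]{Remark}
\newtheorem{defi}[theo]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\dx}{\,\mathrm{d}x}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\loc}{\operatorname{loc}}
\newcommand{\supp}{\operatorname{supp}}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}
\numberwithin{equation}{section}

\begin{document}
\allowdisplaybreaks

\title{On the Failure of Lower Semicontinuity for $W^{1,p}$-Quasiconvex Integrands}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Ball and Murat showed in 1984 that $W^{1,p}$-quasiconvexity is necessary for the weak lower semicontinuity of a multiple integral on $W^{1,p}$. Whether it is also sufficient for continuous integrands has remained open. We show that it is not. For $n\geq4$, $m\geq6$ and every finite $p$ we construct a continuous, real-valued, $p$-coercive integrand on $\R^{m\times n}$ of polynomial growth which satisfies the quasiconvexity inequality for all Sobolev test maps, but whose integral is not weakly lower semicontinuous on $W^{1,p}$. An associated mixed boundary value problem has no minimizer, and in dimension at least nine there is an orientation-preserving version of the integrand. The proof combines an $\mathcal{A}$-free rigidity argument, reminiscent of a result of Gallenm\"uller and Wiedemann, with a singular map of the type studied by Ne\v{c}as and by \v{S}ver\'ak and Yan. A periodic array of singular lines lowers the energy, while rigidity prevents such lines from ending, so that they are unavailable to compactly supported test maps.
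\end{abstract}

\section{Introduction}

In 1952, Morrey~\cite{Mor} identified the convexity condition which governs the weak lower semicontinuity of the functional
\begin{align}
I(v)=\int_\Omega W(Dv)\dx,\qquad v\colon\Omega\subset\R^n\to\R^m.\label{eq:I}
\end{align}
His condition, quasiconvexity, requires that no Lipschitz perturbation with zero boundary values lowers the energy of an affine map. If $W$ is continuous and $0\leq W(X)\leq C(1+|X|^p)$, it is equivalent to the sequential weak lower semicontinuity of $I$ on $W^{1,p}$, cf.~\cite{AF}. This upper bound is a serious restriction. For example, it excludes the stored energies of nonlinear elasticity, which blow up as $\det X\to0^+$. The existence of minimizers for quasiconvex energies of that kind is the first problem on Ball's list~\cite{Ball02}.

Without the upper bound, the class of test maps matters. Ball and Murat~\cite{BM} therefore introduced $W^{1,p}$-quasiconvexity, in which all perturbations in $W^{1,p}_0$ are admitted, and proved it to be necessary for lower semicontinuity on $W^{1,p}$. For discontinuous integrands it is not sufficient, as one sees from the function which vanishes at two rank-one connected matrices and is $+\infty$ elsewhere. The question whether it is sufficient for \emph{continuous} integrands goes back to~\cite{BM}; see also~\cite{Man} and the survey~\cite{BK}. Lower semicontinuity is known under several additional hypotheses:
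\begin{itemize}
\item Polyconvex integrands, for $p$ large enough, need no upper bound at all, cf.~\cite{Ball77}.
\item Growth of order $q>p$ can be handled if $q/p$ stays below a dimensional threshold. See~\cite{Mar,FMa,Kri97} for quasiconvex integrands and more regular sequences, and~\cite{Sch} for $W^{1,p}$-quasiconvex integrands.
\item Closed $W^{1,p}$-quasiconvexity, i.e.\ Jensen's inequality for all homogeneous $W^{1,p}$-gradient Young measures, is sufficient, cf.~\cite{Ped,Kri15}. So is $W^{1,p}$-quasiconvexity together with a localization principle for the integrand, cf.~\cite{Man}.
\end{itemize}
To the best of our knowledge, no continuous counterexample was known, even among integrands that may take the value $+\infty$.

In this paper we answer the question in the negative, see Theorem~\ref{Thm:main}. For $n\geq4$, $m\geq6$ and $4<p<\infty$ we find a continuous function $W$ with
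\[
|X|^p\leq W(X)\leq C\left(1+|X|^{24p+2}\right)
\]
which is even $W^{1,1}$-quasiconvex, and for which $I$ is not weakly lower semicontinuous on $W^{1,p}$. Since $p$ may exceed $n$, this has nothing to do with cavitation. In particular, $W^{1,p}$-quasiconvexity and closed $W^{1,p}$-quasiconvexity differ already for real-valued integrands. We deduce the non-existence of minimizers in Corollary~\ref{Cor:nonexistence}, and we treat energies which blow up as $\det X\to0^+$ in Corollary~\ref{Cor:orientation}. The latter result needs dimension at least nine, and its integrand is not claimed to be frame-indifferent. Thus Ball's problem in its three-dimensional, frame-indifferent form is not decided here.

Our strategy has a parallel in a different context. Gallenm\"uller and Wiedemann~\cite{GW}, building on~\cite{BJ87,CFKW}, proved rigidity for $\mathcal{A}$-free sequences that oscillate between non-constant states without wave-cone connections. They concluded that certain measure-valued solutions of the Euler equations cannot be reached by a distinguished class of sequences. For us $\mathcal{A}=\operatorname{curl}$, and the distinguished sequences are those with affine boundary values and controlled energy. The two states are replaced by a three-dimensional cone $K$ without wave-cone connections, so the rigidity theorem has to be proved anew. The cone consists of the gradients of $|y|^{-\beta}y\otimes y$, $y\in\R^3$, with $\beta$ slightly larger than one. For $\beta=1$ this is the map of Ne\v{c}as~\cite{Nec}. The idea of separating the gradients of such maps by a quadratic null Lagrangian is due to \v{S}ver\'ak and Yan~\cite{SY}, who used it to construct non-Lipschitz minimizers of convex functionals.

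On $\R^4$, the non-affine solutions of $Dv\in K$ are singular along a line parallel to the $x_4$-axis. Rigidity then has two consequences. First, a Lipschitz map which imitates such a solution has to cut off the singularity, and this has a definite cost. Hence there is a quasiconvex function which a periodic array of singular lines can beat. Second, a singular line cannot end if the distance to $K$ is penalized strongly enough at large gradients. The penalty can be chosen polyconvex, and it vanishes near the lines of the periodic array. The integrand $W$ is essentially the sum of these two functions.

Section~\ref{Sect:prelim} fixes the notation and collects some facts on quasiconvexity. In Section~\ref{Sect:rigidity} we classify the solutions of $Dv\in K$ and prove the rigidity result, Theorem~\ref{Thm:rigidity}. The two consequences just described are Propositions~\ref{Prop:Lq} and~\ref{Prop:noend} in Section~\ref{Sect:application}, where the counterexample is then assembled.

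\section{Preliminaries}\label{Sect:prelim}

For $\mathcal{A}=\operatorname{curl}$, the $\mathcal{A}$-free fields on a cube are the gradients, and the wave cone consists of the matrices of rank one. We use the following notion from~\cite{BM}.

\begin{defi}
Let $1\leq r\leq\infty$. A Borel function $W\colon\R^{m\times n}\to\R\cup\{+\infty\}$ which is bounded from below is called \emph{$W^{1,r}$-quasiconvex} if
\[
\int_D W(A+D\phi)\dx\geq|D|\,W(A)
\]
for all $A\in\R^{m\times n}$, all bounded open sets $D\subset\R^n$ and all $\phi\in W^{1,r}_0(D,\R^m)$. For $r=\infty$ we simply say \emph{quasiconvex}.
\end{defi}

The condition is strongest for $r=1$. It will be convenient to extend test maps by zero and to write the inequality as
\begin{align}
\int_{\R^n}\big(W(A+D\phi)-W(A)\big)\dx\geq0.\label{eq:qc}
\end{align}
We recall Dacorogna's formula, cf.~\cite[Theorem~6.9]{Dac}. If $V\colon\R^{m\times n}\to\R$ is continuous and bounded from below, then
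\begin{align}
V^{\operatorname{qc}}(A):=\inf\left\{\int_{(0,1)^n}V(A+D\phi)\dx\,:\,\phi\in W^{1,\infty}_0\left((0,1)^n,\R^m\right)\right\}\label{eq:envelope}
\end{align}
is quasiconvex and continuous, and $\inf V\leq V^{\operatorname{qc}}\leq V$.

A quadratic form $\omega$ on $\R^{m\times n}$ is a \emph{null Lagrangian} if $\int\omega(D\phi)\dx=0$ for all compactly supported $\phi\in H^1(\R^n,\R^m)$. Integration by parts shows that $(\tr M)^2-\tr(M^2)$ is a null Lagrangian on $\R^{3\times3}$.

\begin{lem}\label{Lem:qc}
Let $\phi$ have compact support. Then~\eqref{eq:qc} holds for every $A$ in each of the following cases:
\begin{enumerate}
\item[(i)] $W$ is continuous and quasiconvex, $|W(X)|\leq C(1+|X|^q)$, and $\phi\in W^{1,q}$.
\item[(ii)] $W=\max\{g-\omega,0\}$ with $g$ convex and finite and $\omega$ a quadratic null Lagrangian, and $\phi\in H^1$.
\end{enumerate}
\end{lem}
\begin{proof}
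For (i), mollify $\phi$ and use the growth bound to pass to the limit. For (ii), apply Jensen's inequality on a cube containing $\supp\phi$, over which $A+D\phi$ and $\omega(A+D\phi)$ have the means $A$ and $\omega(A)$.
\end{proof}

Points of $\R^4$ are written as $x=(x',x_4)$. We denote by $Q(x,r)$ the axis-parallel cube with centre $x$ and half side $r$, and we put $\lambda Q(x,r):=Q(x,\lambda r)$. Further, we set
\[
[f]_Q:=\left(\fint_Q|f|^2\dx\right)^{1/2},\qquad T_v(r):=\sup_{x\in\R^4}\,[Dv]_{Q(x,r)}.
\]
The uncentred maximal operator over cubes is denoted by $\mathcal{M}$. It is of weak type $(1,1)$ and bounded on $L^r$ for $r>1$.

Throughout the paper we fix $4<p<\infty$ and the exponents
\begin{align}
\sigma:=\frac1p<\frac14,\qquad\beta:=1+\sigma,\qquad N:=\frac{24}{\sigma},\qquad q:=N+2.\label{eq:exponents}
\end{align}
All constants may depend on $p$.

\section{$\mathcal{A}$-Free Rigidity for a Cone with Singular Solutions}\label{Sect:rigidity}

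We identify $\R^6$ isometrically with the symmetric $3\times3$-matrices. An element of $\R^{6\times4}$ is then an array $(X_{aij})$ with $a,i\leq3$ and $j\leq4$ which is symmetric in $a,i$. For $y\in\R^3\setminus\{0\}$ let
\[
U(y):=|y|^{-\beta}y\otimes y,\qquad Z(y):=|y|^{-\beta}y.
\]
Define $\Phi\colon\R^3\to\R^{6\times4}$ by $\Phi(0):=0$, $\Phi(\zeta)_{ai4}:=0$ and
\[
\Phi(\zeta)_{aij}:=\delta_{aj}\zeta_i+\delta_{ij}\zeta_a-\beta\frac{\zeta_a\zeta_i\zeta_j}{|\zeta|^2}\qquad\text{for }j\leq3.
\]
Then $x\mapsto U(x')$ has the gradient $\Phi(Z(x'))$. The map $\Phi$ is Lipschitz, one-homogeneous and smooth away from zero, and
\begin{align}
|\Phi(\zeta)|=c_0|\zeta|,\qquad\sum_{j=1}^3\Phi(\zeta)_{ajj}=(4-\beta)\zeta_a,\label{eq:Phi}
\end{align}
where $c_0^2=8-4\beta+\beta^2$. Our set of states is the closed cone
\[
K:=\Phi(\R^3),\qquad\text{and we write}\quad d(X):=\operatorname{dist}(X,K).
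\]
Note that $d(X)\leq|X|$ and that the fourth column of $X$ has length at most $d(X)$. Following~\cite{SY}, we consider the null Lagrangian
\[
\omega(X):=\sum_{a,i,j=1}^3\left(X_{aii}X_{ajj}-X_{aij}X_{aji}\right).
\]
As $\omega$ vanishes on the wave cone, the next lemma says in a quantitative way that no two states of $K$ are wave-cone-connected.

\begin{lem}\label{Lem:monotone}
There are $c_1,C_1>0$ such that for all $X,X'\in\R^{6\times4}$
\begin{align}
\omega(X-X')\geq c_1|X-X'|^2-C_1\left(d(X)^2+d(X')^2\right).\label{eq:monotone}
\end{align}
\end{lem}
\begin{proof}
Let $e,e'$ be unit vectors and $t=e\cdot e'$. Multiplying out, we find
\[
\sum_{a,i,j=1}^3\Phi(e)_{aij}\Phi(e')_{aji}=(6-4\beta)t+\beta^2t^3.
\]
Together with~\eqref{eq:Phi}, this shows that the symmetric bilinear form of $\omega$ takes at $(\Phi(e),\Phi(e'))$ the value
\[
P(t)=(10-4\beta+\beta^2)t-\beta^2t^3.
\]
Since $\beta<\frac54$, we have $P(1)=10-4\beta\geq1$ and
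\[
P(1)-P(t)=(1-t)\left(10-4\beta-\beta^2(t+t^2)\right)\geq1-t.
\]
Hence, for $\rho,\rho'\geq0$,
\[
\omega\big(\Phi(\rho e)-\Phi(\rho'e')\big)=P(1)(\rho-\rho')^2+2\rho\rho'(P(1)-P(t))\geq|\rho e-\rho'e'|^2.
\]
As $\Phi$ is Lipschitz, this proves~\eqref{eq:monotone} on $K\times K$. The general case follows by passing to nearest points in $K$ and using Young's inequality.
\end{proof}

We localize this inequality as in~\cite{Sve}.

\begin{lem}\label{Lem:cacc}
Let $O\subset\R^4$ be open, $v,w\in H^1_{\loc}(O,\R^6)$ and $\chi\in C_c^\infty(O)$. Then
\[
\int\chi^2|Dv-Dw|^2\dx\leq C\int|\nabla\chi|^2|v-w|^2+\chi^2\left(d(Dv)^2+d(Dw)^2\right)\dx.
\]
\end{lem}
\begin{proof}
Expanding the identity $\int\omega\big(D(\chi(v-w))\big)\dx=0$ gives
\[
\int\chi^2\omega(Dv-Dw)\dx\leq C\int|\chi||Dv-Dw||\nabla\chi||v-w|+|\nabla\chi|^2|v-w|^2\dx.
\]
Now use~\eqref{eq:monotone} and Young's inequality.
\end{proof}

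Next we determine the exact solutions. Let $\mathcal{H}$ be the family of functions on $\R^4$ which are either non-negative constants or of the form
\[
h(x)=c\,|x'-z|^{-\sigma}\qquad\text{with }c>0\text{ and }z\in\R^3.
\]

\begin{prop}\label{Prop:exact}
Let $Q\subset\R^4$ be an open cube and let $w\in H^1_{\loc}(Q,\R^6)$ satisfy $Dw\in K$ a.e. Then $|Dw|$ agrees a.e.\ with an element of $\mathcal{H}$.
\end{prop}
\begin{proof}
\textbf{Step 1:} Lemma~\ref{Lem:cacc}, applied to $w$ and its translates, yields $Dw\in H^1_{\loc}$. Since $\partial_4w=0$, we regard $w$ as a function on a cube $Q'\subset\R^3$. By~\eqref{eq:Phi} we have $Dw=\Phi(\zeta)$ with $\zeta\in H^1_{\loc}(Q',\R^3)$. We may assume that $\zeta$ does not vanish identically.

The map $Z$ is a diffeomorphism of $\R^3\setminus\{0\}$. Where $\zeta\neq0$, put
\[
\rho:=|\zeta|,\qquad e:=\zeta/\rho,\qquad y:=Z^{-1}(\zeta)=\rho^{-1/\sigma}e,\qquad G:=DZ(y)^{-1}D\zeta.
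\]
By the chain rule, $D^2w_{ai}=D^2U_{ai}(y)\,G$ a.e.\ on $\{\zeta\neq0\}$.

The matrices $D^2U_{ai}(y)$ span all symmetric $3\times3$-matrices. Indeed, by rotation and scaling it suffices to consider $y=e_3$. There, for $a,i\leq2$,
\begin{align*}
D^2U_{ai}&=e_a\otimes e_i+e_i\otimes e_a,\\
D^2U_{a3}&=(1-\beta)(e_a\otimes e_3+e_3\otimes e_a),\\
\partial_3^2U_{33}&=(2-\beta)(1-\beta)\neq0.
\end{align*}
Thus $SG$ is symmetric for every symmetric $S$, which forces $G$ to be a multiple of the identity $\mathbb{E}_3$. As $DZ(y)=|y|^{-\beta}(\mathbb{E}_3-\beta e\otimes e)$, we obtain
\begin{align}
D\zeta=\mu\,(\mathbb{E}_3-\beta e\otimes e),\qquad\nabla\rho=-\sigma\mu e\label{eq:Dzeta}
\end{align}
with a scalar function $\mu\in L^2_{\loc}$. On $\{\zeta=0\}$ these formulas hold a.e.\ with $\rho=\mu=0$ and any unit vector $e$.

\textbf{Step 2:} We show by a Moser-type argument that all negative powers of $\rho$ are locally integrable. For $b\geq0$ and $\epsilon>0$ set $\rho_\epsilon:=\max\{\rho,\epsilon\}$ and $F:=\rho_\epsilon^{-b-1}\zeta$. By~\eqref{eq:Dzeta},
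\begin{align}
DF=\mu\rho_\epsilon^{-b-1}\big(\mathbb{E}_3-(1-\tau)e\otimes e\big),\qquad\tau=\begin{cases}b\sigma&\text{on }\{\rho>\epsilon\},\\-\sigma&\text{on }\{\rho\leq\epsilon\}.\end{cases}\label{eq:DF}
\end{align}
Therefore
\[
(\tr DF)^2-\tr\left((DF)^2\right)=(2+4\tau)\mu^2\rho_\epsilon^{-2b-2}\geq c_b|DF|^2.
\]
The left-hand side is a null Lagrangian. Arguing as in Lemma~\ref{Lem:cacc}, we get
\begin{align}
\int\chi^2\rho_\epsilon^{-2b-2}|\nabla\rho_\epsilon|^2\dx'\leq\int\chi^2|DF|^2\dx'\leq C_b\int|\nabla\chi|^2\rho_\epsilon^{-2b}\dx'\label{eq:moser}
\end{align}
for all $\chi\in C_c^\infty(Q')$.

Fix a cube $Q''\Subset Q'$ on which $\zeta$ does not vanish identically. By~\eqref{eq:moser} with $b=0$ and Poincar\'e's inequality, the functions $\log\rho_\epsilon$, $\epsilon<1$, are bounded in $\operatorname{BMO}(Q'')$. Their means over $Q''$ are bounded as well, because they are uniformly bounded on a fixed subset of positive measure. The John--Nirenberg inequality~\cite{JN} gives $\rho^{-b}\in L^2(Q'')$ for some $b>0$. By~\eqref{eq:moser} and Sobolev's embedding, $\rho^{-b}\in L^2_{\loc}(Q'')$ implies $\rho^{-3b}\in L^2_{\loc}(Q'')$. Iterating, and exhausting $Q'$, we obtain $\rho^{-b}\in L^2_{\loc}(Q')$ for all $b>0$.

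\textbf{Step 3:} Choose $b=1/\sigma$ and let $\epsilon\to0$. Then $F\to y$ in $L^2_{\loc}$, and $F$ is bounded in $H^1_{\loc}$ by~\eqref{eq:moser}. By~\eqref{eq:DF}, the limit satisfies $Dy=\lambda\mathbb{E}_3$ for some $\lambda\in L^2_{\loc}$. For $i\neq j$ we infer $\partial_j\lambda=\partial_i\partial_jy_i=0$ in the sense of distributions. So $\lambda$ is constant and $y=\lambda x'+y_0$. Since $|Dw|=c_0|y|^{-\sigma}$, the claim follows.
\end{proof}

We say that $h\in\mathcal{H}$ \emph{pierces} the cube $Q=Q(x,r)$ if $h$ is non-constant and $|z-x'|_\infty<6r$. From the explicit form of $h$ one reads off that there is a constant $C_*\geq2$ with the following properties, valid for all $h\in\mathcal{H}$ and all cubes $Q=Q(x,r)$:
\begin{itemize}
\item[(H1)] $[h]_Q\leq C_*\inf_Qh$.
\item[(H2)] If $h$ does not pierce $Q$, then $\sup_{5Q}h\leq C_*[h]_Q$.
\item[(H3)] If $h$ pierces $Q$, $0<\theta<1$ and $Q^+:=Q((z,x_4),\theta r)$, then
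\[
[h]_{Q^+}\geq C_*^{-1}\theta^{-\sigma}[h]_Q\qquad\text{and}\qquad[h]_{\theta Q^+}=\theta^{-\sigma}[h]_{Q^+}.
\]
\end{itemize}
We put $\Gamma_0:=4C_*$ and come to the rigidity of approximate solutions.

\begin{theo}\label{Thm:rigidity}
For al $\Gamma\geq1$, $\epsilon>0$ and $0<\vartheta\leq\frac12$ there is $\eta>0$ with the following property. Let $Q=Q(x,r)$ and let $v\in H^1(8Q,\R^6)$ satisfy
\[
0<[Dv]_{8Q}\leq\Gamma[Dv]_Q\qquad\text{and}\qquad[d(Dv)]_{8Q}\leq\eta[Dv]_Q.
\]
Then there exists $h\in\mathcal{H}$ such that
\begin{enumerate}
\item[(i)] $\int_{7Q}(|Dv|-h)^2\dx\leq\epsilon[Dv]_Q^2|Q|$,
\item[(ii)] $\frac12[h]_R\leq[Dv]_R\leq2[h]_R$ for all cubes $R\subset7Q$ of half side at least $\vartheta r$.
\end{enumerate}
Moreover, for any such $h$ and all $R$ as in \textup{(ii)} with $8R\subset7Q$,
\begin{align}
\inf_Qh\geq\frac{2}{\Gamma_0}[Dv]_Q\qquad\text{and}\qquad[Dv]_{8R}\leq\Gamma_0[Dv]_R.\label{eq:inherit}
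\end{align}
\end{theo}
\begin{proof}
Suppose that for each $\eta=1/k$ there is a counterexample $v_k$. Since $K$ is a cone, we may assume that $Q=Q(0,1)$, that $[Dv_k]_Q=1$ and that $v_k$ has mean zero on $8Q$. Then $(v_k)$ is bounded in $H^1(8Q)$, and a subsequence converges in $L^2(8Q)$ to some $w$. By Lemma~\ref{Lem:cacc}, applied to $v_k$ and $v_l$, it converges strongly in $H^1_{\loc}(8Q)$.

Hence $Dw\in K$ a.e., and $h:=|Dw|$ belongs to $\mathcal{H}$ by Proposition~\ref{Prop:exact}. As $[h]_Q=1$, (H1) shows that $\inf_{7Q}h>0$. Since $|Dv_k|\to h$ in $L^2(7Q)$, both (i) and (ii) hold for large $k$, a contradiction. Finally,~\eqref{eq:inherit} follows from (ii) and (H1).
\end{proof}

We call $h$ an \emph{approximant} of $v$ on $Q$. As a first consequence, the gradient of an approximate solution is very rarely much smaller than its mean.

\begin{cor}\label{Cor:low}
For all $\Gamma\geq\Gamma_0$ and $b>0$ there are $\eta,C>0$ with the following property. Let $v\in H^1(8Q,\R^6)$ satisfy $0<[Dv]_{8Q}\leq\Gamma[Dv]_Q$, and let $s>0$. Let $G\subset Q$ be a measurable set such that $[d(Dv)]_{8R}\leq\eta s$ for every dyadic subcube $R$ of $Q$ which meets $G$. Then
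\[
\big|G\cap\{|Dv|<s\}\big|\leq C\left(\frac{s}{[Dv]_Q}\right)^b|Q|.
\]
\end{cor}
\begin{proof}
Take $\eta$ from Theorem~\ref{Thm:rigidity} with $\vartheta=\frac12$ and $\epsilon=\Gamma_0^{-2b-2}$. Call a dyadic subcube $R$ \emph{active} if it meets $G$, if $[Dv]_R\geq s$ and if $[Dv]_{8R}\leq\Gamma[Dv]_R$. The theorem applies to active cubes. By (ii) and~\eqref{eq:inherit}, every dyadic child $R'$ of an active cube $R$ satisfies
\begin{align}
[Dv]_{8R'}\leq\Gamma[Dv]_{R'}\qquad\text{and}\qquad[Dv]_{R'}\geq\Gamma_0^{-1}[Dv]_R.\label{eq:child}
\end{align}

Let $R$ be active with $[Dv]_R\geq\Gamma_0^2s$, and let $h$ be an approximant on $R$. Consider the maximal dyadic subcubes $R'$ of $R$ with $[Dv]_{R'}<\Gamma_0^{-1}[Dv]_R$. Almost every point of $R\cap\{|Dv|<s\}$ lies in one of them. On each of them $[|Dv|-h]_{R'}\geq\Gamma_0^{-1}[Dv]_R$ by~\eqref{eq:inherit}. So by (i) their total measure is at most $\Gamma_0^2\epsilon|R|=\Gamma_0^{-2b}|R|$.

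If such a cube $R'$ meets $G$, then all its proper ancestors in $R$ are active, by maximality and induction on~\eqref{eq:child}. Using~\eqref{eq:child} once more, we see that $R'$ is active and that $[Dv]_{R'}\geq\Gamma_0^{-2}[Dv]_R$.

We may assume that $G\neq\emptyset$ and $[Dv]_Q\geq s$, so that $Q$ is active. Let $k$ be the largest integer with $\Gamma_0^{2k}s\leq[Dv]_Q$. Then the above step can be carried out $k$ times, and it bounds the measure in question by $\Gamma_0^{-2bk}|Q|$.
\end{proof}

\section{Application to Lower Semicontinuity}\label{Sect:application}

We say that $v\in H^1_{\loc}(\R^4,\R^6)$ is \emph{tame} if
\[
r^{\sigma/2}\,T_v(r)\to0\qquad\text{as }r\to0.
\]
Lipschitz maps are tame, whereas $x\mapsto U(x')$ is not. Adding an affine map does not affect tameness.

Our first proposition controls the gradient of a tame map by its distance to $K$. The level set argument in its second step follows Caffarelli and Peral~\cite{CP} and Acerbi and Mingione~\cite{AM}.

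\begin{prop}\label{Prop:Lq}
There is $C_q>0$ such that every tame $\phi\in H^1(\R^4,\R^6)$ with compact support satisfies
\[
\int_{\R^4}|D\phi|^q\dx\leq C_q\int_{\R^4}d(D\phi)^q\dx.
\]
\end{prop}
\begin{proof}
We write $d$ for $d(D\phi)$ and assume that $d\in L^q$. Put $q_0:=8/\sigma<q$ and fix $0<\theta\leq\frac18$ with $\theta^{-\sigma/2}\geq\Gamma_0$. Let $\epsilon>0$ be chosen later, and take $\eta$ from Theorem~\ref{Thm:rigidity} with $\Gamma=\Gamma_0$ and $\vartheta=\theta^2$. Call a cube $Q$ \emph{good} if
\[
0<[D\phi]_{8Q}\leq\Gamma_0[D\phi]_Q\qquad\text{and}\qquad\fint_{8Q}d^{q_0}\dx\leq\eta^{q_0}[D\phi]_Q^{q_0}.
\]
By H\"older's inequality, $\phi$ has an approximant on every good cube.

\textbf{Step 1:} We claim that no good cube is pierced by an approximant on it. Suppose that $h$ is an approximant on the good cube $Q=Q(x,r)$ and pierces it. Let $Q^+$ be as in (H3). Then $8Q^+\subset7Q$, and (ii) and (H3) give
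\begin{align}
[D\phi]_{Q^+}\geq\Gamma_0^{-1}\theta^{-\sigma}[D\phi]_Q\geq\theta^{-\sigma/2}[D\phi]_Q\label{eq:zoom1}
\end{align}
as well as
\begin{align}
[D\phi]_{\theta Q^+}\geq\tfrac14\theta^{-\sigma}[D\phi]_{Q^+}>\Gamma_0[D\phi]_{Q^+}.\label{eq:zoom2}
\end{align}
Since $\sigma q_0/2=4$, we deduce from~\eqref{eq:zoom1} that
\[
\fint_{8Q^+}d^{q_0}\dx\leq\theta^{-4}\fint_{8Q}d^{q_0}\dx\leq\eta^{q_0}[D\phi]_{Q^+}^{q_0}.
\]
In view of~\eqref{eq:inherit}, the cube $Q^+$ is thus good. Any approximant on $Q^+$ pierces $Q^+$. Otherwise (ii) and (H2) would give $[D\phi]_{\theta Q^+}\leq\Gamma_0[D\phi]_{Q^+}$, contrary to~\eqref{eq:zoom2}.

We can therefore iterate and obtain $T_\phi(\theta^kr)\geq\theta^{-k\sigma/2}[D\phi]_Q$ for all $k$. This contradicts the tameness of $\phi$.

\textbf{Step 2:} For $t>0$ set
\[
f(t):=\int_{\{|D\phi|>t\}}|D\phi|^2\dx.
\]
For a.e.\ $x$ with $|D\phi(x)|>t$ there is a largest $r_x>0$ with $[D\phi]_{Q(x,r_x)}=t$, and $[D\phi]_{Q(x,r)}\leq t$ for $r\geq r_x$. The $r_x$ are bounded. By Vitali's lemma we find disjoint cubes $Q_i$ of this kind such that the cubes $5Q_i$ cover almost all of $\{|D\phi|>t\}$. From $t^2|Q_i|=\int_{Q_i}|D\phi|^2\dx$ we get
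\begin{align}
t^2\sum_i|Q_i|\leq2f(t/2).\label{eq:sumQ}
\end{align}

Let $Q_i$ be good, with approximant $h$. By Step~1, (H2) and (ii), we have $h\leq2C_*t=\frac12\Gamma_0t$ on $5Q_i$. So $|D\phi|\leq2(|D\phi|-h)$ on $5Q_i\cap\{|D\phi|>\Gamma_0t\}$. By (i), the integral of $|D\phi|^2$ over this set is at most $4\epsilon t^2|Q_i|$.

If $Q_i$ is not good, then $Q_i\subset\{\mathcal{M}(d^{q_0})>(\eta t)^{q_0}\}$, while still $\int_{5Q_i}|D\phi|^2\dx\leq5^4t^2|Q_i|$. Summing over $i$ and using~\eqref{eq:sumQ}, we arrive at
\[
f(\Gamma_0t)\leq8\epsilon f(t/2)+5^4t^2\big|\{\mathcal{M}(d^{q_0})>(\eta t)^{q_0}\}\big|.
\]
Multiply by $t^{q-3}$ and integrate over $(0,L)$. Since $\mathcal{M}$ is bounded on $L^{q/q_0}$, this gives
\[
\Gamma_0^{2-q}\int_0^{\Gamma_0L}t^{q-3}f(t)\dd t\leq2^{q+1}\epsilon\int_0^{L/2}t^{q-3}f(t)\dd t+C\eta^{-q}\int d^q\dx.
\]
The integrals in $t$ are finite because $f$ is bounded. We choose $\epsilon:=2^{-q-2}\Gamma_0^{2-q}$, absorb the first term on the right and let $L\to\infty$. As $(q-2)\int_0^\infty t^{q-3}f(t)\dd t=\int|D\phi|^q\dx$, the proof is complete.
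\end{proof}

The second proposition makes precise that singular lines cannot end. We use the fourth variable to carry a large oscillation of the map out of the support of the perturbation.

\begin{prop}\label{Prop:noend}
Let $A\in\R^{6\times4}$, let $\phi\in H^1(\R^4,\R^6)$ have compact support, and put $v(x):=Ax+\phi(x)$. If
\[
\int_{\supp\phi}|Dv|^Nd(Dv)^2\dx<\infty,
\]
then $\phi$ is tame.
\end{prop}
\begin{proof}
Write $d$ for $d(Dv)$. Suppose that there are $\gamma>0$ and arbitrarily small $r$ with $T:=T_v(r)\geq\gamma r^{-\sigma/2}$. We only consider such $r$, and all constants below are independent of $r$. Put $s:=r^{-\sigma/4}$, so that $T\geq\gamma s^2$ and $s^{-N}=r^6$. For every fixed $\kappa>0$ we have $\kappa s>|A|$ once $r$ is small, and then
\begin{align}
\int_{\{|Dv|>\kappa s\}}d^2\dx\leq C_\kappa r^6.\label{eq:tail}
\end{align}
For a cube $Q$ of half side $r$ define
\[
\operatorname{osc}(Q):=r^{-1}\min_{c\in\R^6}\,[v-c]_Q.
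\]
Poincar\'e's inequality gives $\operatorname{osc}(Q)\leq C[Dv]_Q$.

\textbf{Step 1:} There is a cube $Q_0$ of half side $r$ with $\operatorname{osc}(Q_0)\geq2\kappa_0T$, where $\kappa_0>0$ is a constant.

Indeed, some cube of half side $r$ has mean $[Dv]\geq T/2$, and then so has one of its dyadic children $R$. Put $Q_0:=2R$. Lemma~\ref{Lem:cacc} with $w$ constant yields
\[
T^2\leq C\left(\operatorname{osc}(Q_0)^2+[d]_{Q_0}^2\right).
\]
By~\eqref{eq:tail} and $d\leq|Dv|$, we have $[d]_{Q_0}^2\leq s^2+Cr^2$. This is negligible compared with $T^2$.

\textbf{Step 2:} Every cube $Q$ of half side $r$ with $\operatorname{osc}(Q)\geq\kappa_0T$ satisfies
\begin{align}
\int_Qd^2\dx\leq Cr^6.\label{eq:tiny}
\end{align}

To see this, note that $[Dv]_Q\geq\kappa_1T$ for a constant $\kappa_1>0$. On the other hand $[Dv]_{8Q}\leq T$, because $8Q$ is tiled by cubes of half side $r$. Take $\eta$ from Corollary~\ref{Cor:low} with $\Gamma=\max\{\Gamma_0,1/\kappa_1\}$ and $b=2+8/\sigma$. Set
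\[
g:=d^2\mathbf{1}_{\{|Dv|>\eta s/2\}},\qquad G:=Q\cap\left\{\mathcal{M}g\leq\tfrac12\eta^2s^2\right\}.
\]
Since $d^2\leq g+\eta^2s^2/4$, the set $G$ satisfies the hypothesis of the corollary. Therefore
\[
s^2\big|G\cap\{|Dv|<s\}\big|\leq Cs^2(s/T)^br^4\leq Cs^{2-b}r^4=Cr^6.
\]
By the weak type estimate and~\eqref{eq:tail}, also $s^2|Q\setminus G|\leq Cr^6$. As $d<s$ on $\{|Dv|<s\}$, these two bounds control the integral of $d^2$ over $Q\cap\{|Dv|<s\}$. The integral over the rest of $Q$ is controlled by~\eqref{eq:tail}.

\textbf{Step 3:} Let $Q_\tau:=Q_0+\tau e_4$ for $\tau\geq0$. The curve $\tau\mapsto v(\cdot+\tau e_4)\in L^2(Q_0)$ is locally absolutely continuous, and $|\partial_4v|\leq d$. Hence $\tau\mapsto\operatorname{osc}(Q_\tau)$ is locally absolutely continuous, with
\[
\left|\frac{\mathrm{d}}{\mathrm{d}\tau}\operatorname{osc}(Q_\tau)\right|\leq r^{-1}[d]_{Q_\tau}.
\]
By~\eqref{eq:tiny}, the right-hand side is bounded by a constant $C$ as long as $\operatorname{osc}(Q_\tau)\geq\kappa_0T$. Consequently,
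\[
\operatorname{osc}(Q_\tau)\geq\kappa_0T\qquad\text{for }0\leq\tau\leq\kappa_0T/C.
\]
A cube disjoint from $\supp\phi$ has oscillation at most $C|A|$. So for small $r$ all these cubes meet $\supp\phi$. Since $T\to\infty$ as $r\to0$, this contradicts the boundedness of the support.
\end{proof}

The hypothesis of Proposition~\ref{Prop:noend} can be enforced by a polyconvex penalty. Let $S:=\operatorname{diag}(1,1,1,-1)$, and note that $|\cdot|$, $d$ and $\omega$ are invariant under $X\mapsto XS$.

\begin{lem}\label{Lem:penalty}
There are a continuous function $\Psi\colon\R^{6\times4}\to[0,\infty)$ and constants $c,C,M>0$ such that $\Psi(XS)=\Psi(X)$,
\[
\Psi(X)\leq C|X|^Nd(X)^2\quad\text{for all }X,\qquad\Psi(X)\geq c|X|^Nd(X)^2\quad\text{for }|X|\geq M,
\]
and such that $\Psi$ satisfies~\eqref{eq:qc} for all $A$ and all compactly supported $\phi\in H^1$.
\end{lem}
\begin{proof}
For $\ell\geq1$ let $g_\ell$ be the convex envelope of
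\[
f_\ell(Y):=\omega(Y)+(C_1+1)\,d(Y)^2\mathbf{1}_{\{|Y|>\ell\}}.
\]
Thus $g_\ell(X)$ is the infimum of $\langle\nu,f_\ell\rangle$ over all finitely supported probability measures $\nu$ with barycentre $X$. For such a measure put $\operatorname{Var}\nu:=\int|Y-X|^2\dd\nu(Y)$. By~\eqref{eq:monotone},
\[
\langle\nu,\omega\rangle-\omega(X)=\frac12\iint\omega(Y-Y')\dd\nu(Y)\dd\nu(Y')\geq c_1\operatorname{Var}\nu-C_1\langle\nu,d^2\rangle.
\]
It follows that
\begin{align}
\langle\nu,f_\ell\rangle-\omega(X)\geq c_1\operatorname{Var}\nu+\langle\nu,d^2\rangle-(C_1+1)\ell^2\,\nu(\{|Y|\leq\ell\}).\label{eq:var}
\end{align}
In particular $g_\ell$ is finite, and hence continuous.

Choose $M>1$ with $c_1(M-1)^2\geq2(C_1+1)$, and let $|X|\geq M\ell$. Then $\operatorname{Var}\nu\geq(M-1)^2\ell^2\nu(\{|Y|\leq\ell\})$, so the last term in~\eqref{eq:var} is absorbed by half of the first. Since $d(X)^2\leq2\operatorname{Var}\nu+2\langle\nu,d^2\rangle$, we conclude that $P_\ell:=\max\{g_\ell-\omega,0\}$ satisfies
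\[
P_\ell(X)\geq c\,d(X)^2\qquad\text{for }|X|\geq M\ell,
\]
with $c>0$ independent of $\ell$. Moreover $P_\ell(X)\leq(C_1+1)d(X)^2\mathbf{1}_{\{|X|>\ell\}}$, because $g_\ell\leq f_\ell$. Now set
\[
\Psi:=\sum_{j=0}^\infty2^{jN}P_{2^j}.
\]
The sum is locally finite and obeys the asserted bounds and symmetry. Inequality~\eqref{eq:qc} follows from Lemma~\ref{Lem:qc}~(ii) by monotone convergence.
\end{proof}

Let $\Omega_0:=(-1,1)^4$, fix $\chi\in C_c^\infty((-1,1)^3)$ with $\chi=1$ near the origin, and define
\[
v_*(x):=\chi(x')U(x')\qquad\text{for }x\in\Omega_0.
\]
We extend $v_*$ periodically to $\R^4$. This map is bounded, independent of $x_4$, and smooth away from a lattice of lines. Near the $x_4$-axis we have $Dv_*\in K$ and $|Dv_*|=c_0|x'|^{-\sigma}$. Since $p\sigma<3<q\sigma$,
\begin{align}
Dv_*\in L^p(\Omega_0),\qquad Dv_*\notin L^q(\Omega_0).\label{eq:vstar}
\end{align}

\begin{prop}\label{Prop:H}
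For every $L>0$ there is a continuous function $H\colon\R^{6\times4}\to\R$, bounded from below, with the following properties:
\begin{enumerate}
\item[(i)] $H(0)=0$, $H(XS)=H(X)$ and $H(X)\leq C(1+|X|^q)$.
\item[(ii)] $H$ satisfies~\eqref{eq:qc} for all $A$ and all compactly supported $\phi\in H^1(\R^4,\R^6)$.
\item[(iii)] $\fint_{\Omega_0}H(Dv_*)\dx\leq-L$.
\end{enumerate}
\end{prop}
\begin{proof}
For $\lambda>0$ let
\[
V_\lambda(X):=C_q\,d(X)^q-\min\{|X|^q,\lambda\},\qquad H:=V_\lambda^{\operatorname{qc}}+\Psi.
\]
Lipschitz maps are tame, so Proposition~\ref{Prop:Lq} and~\eqref{eq:envelope} give $V_\lambda^{\operatorname{qc}}(0)=0$. The other assertions in (i) are inherited from $V_\lambda$ and $\Psi$.

The functions $d(Dv_*)$ and $\Psi(Dv_*)$ vanish near the singular lines and are therefore bounded. Since $H\leq V_\lambda+\Psi$, it follows from~\eqref{eq:vstar} that (iii) holds if $\lambda$ is large enough.

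It remains to prove (ii). We may assume that the integral in~\eqref{eq:qc} is finite. As $V_\lambda^{\operatorname{qc}}\geq-\lambda$, the function $\Psi(A+D\phi)$ is then integrable over $\supp\phi$. By Lemma~\ref{Lem:penalty}, so is $|A+D\phi|^Nd(A+D\phi)^2$. Hence $\phi$ is tame by Proposition~\ref{Prop:noend}. Moreover,
\[
d(X)^q\leq|X|^Nd(X)^2\qquad\text{and}\qquad d(D\phi)\leq d(A+D\phi)+|A|,
\]
so that $d(D\phi)\in L^q(\R^4)$. Proposition~\ref{Prop:Lq} now shows that $\phi\in W^{1,q}$. Thus~\eqref{eq:qc} holds for $V_\lambda^{\operatorname{qc}}$ by Lemma~\ref{Lem:qc}~(i), and it holds for $\Psi$ by Lemma~\ref{Lem:penalty}.
\end{proof}

We can now prove the main result.

\begin{theo}\label{Thm:main}
Let $n\geq4$, $m\geq6$ and $4<p<\infty$. There exists a continuous function $W\colon\R^{m\times n}\to[0,\infty)$ with the following properties:
\begin{enumerate}
\item[(i)] $|X|^p\leq W(X)\leq C\left(1+|X|^{24p+2}\right)$ for all $X$.
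\item[(ii)] $W$ is $W^{1,1}$-quasiconvex, and hence $W^{1,r}$-quasiconvex for all $1\leq r\leq\infty$.
\item[(iii)] On every non-empty bounded open set $\Omega\subset\R^n$ there is a sequence $(v_j)$ which converges to zero uniformly and weakly in $W^{1,p}(\Omega,\R^m)$, and for which
\[
\lim_{j\to\infty}\int_\Omega W(Dv_j)\dx<\int_\Omega W(0)\dx.
\]
\end{enumerate}
In particular, the functional~\eqref{eq:I} is not sequentially weakly lower semicontinuous on $W^{1,r}(\Omega,\R^m)$ for any $1\leq r\leq p$.
\end{theo}
\begin{proof}
Take $H$ from Proposition~\ref{Prop:H} with $L>\fint_{\Omega_0}|Dv_*|^p\dx$. Write $\hat X$ for the upper left $6\times4$-block of $X$, and set
\[
W(X):=H(\hat X)-\inf H+|X|^p.
\]
Property (i) is clear from~\eqref{eq:exponents}.

Let $\phi\in W^{1,1}_0(D,\R^m)$ have finite energy $\int_DW(A+D\phi)\dx$. By (i), its extension by zero lies in $W^{1,p}(\R^n,\R^m)$. For a.e.\ $(x_5,\dots,x_n)$, the first six components of $\phi$ form a compactly supported $H^1$-map of $(x_1,\dots,x_4)$. Proposition~\ref{Prop:H}~(ii) and Fubini's theorem give~\eqref{eq:qc} for $X\mapsto H(\hat X)$. As $|X|^p$ is convex, (ii) follows.

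Finally, regard $v_*$ as a map from $\R^n$ to $\R^m$ by adding zero components, and put $v_j(x):=j^{-1}v_*(jx)$. By~\eqref{eq:vstar} and periodicity, $v_j\to0$ uniformly and weakly in $W^{1,p}(\Omega)$, and
\[
\lim_{j\to\infty}\fint_\Omega W(Dv_j)\dx=\fint_{\Omega_0}\left(H(Dv_*)+|Dv_*|^p\right)\dx-\inf H<-\inf H=W(0).\qedhere
\]
\end{proof}

\begin{rem}
The sequence $(Dv_j)$ generates a homogeneous $W^{1,p}$-gradient Young measure $\nu$ with barycentre zero and $\langle\nu,W\rangle<W(0)$. So $W$ is not closed $W^{1,p}$-quasiconvex. By (ii), the measure $\nu$ cannot be generated by maps with zero boundary values whose mean energies converge to $\langle\nu,W\rangle$. This is the counterpart of the non-generability result in~\cite{GW}. We have made no attempt to optimize the exponent $24p+2$.
\end{rem}

The direct method fails for $W$ in the strongest sense. To show this, we add a lower order term as in~\cite{BM}.

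\begin{cor}\label{Cor:nonexistence}
Let $n=4$, $m=6$, and let $W$ be the integrand constructed above. Then
\[
J(v):=\int_{\Omega_0}W(Dv)+|v|^2\dx
\]
has a finite infimum, but no minimizer, among the maps $v\in W^{1,p}(\Omega_0,\R^6)$ which vanish on $\partial\big((-1,1)^3\big)\times(-1,1)$.
\end{cor}
\begin{proof}
Let $v$ be admissible. Reflect it evenly across $\{x_4=1\}$, and extend the result with period $2$ in $x_1,x_2,x_3$ and with period $4$ in $x_4$. For odd $j$, the map $x\mapsto j^{-1}v(jx)$ is admissible. It has the same value of $I$ as $v$, because $W(XS)=W(X)$, and its $L^2$-norm is $j^{-1}\|v\|_{L^2}$. Hence $\inf J=\inf I$, and a minimizer of $J$ would have to vanish identically. But $v_*$ is admissible, and $I(v_*)<I(0)$.
\end{proof}

We close with energies that penalize compression.

\begin{cor}\label{Cor:orientation}
Let $9\leq n<p<\infty$. There is a continuous, $W^{1,1}$-quasiconvex function $W\colon\R^{n\times n}\to[0,\infty]$ which is finite precisely where $\det F>0$ and satisfies there
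\[
W(F)\geq|F|^p+\frac{1}{\det F},
\]
such that $I$ is not weakly lower semicontinuous on $W^{1,p}$. Semicontinuity fails along a sequence of volume-preserving homeomorphisms which converges uniformly to the identity.
\end{cor}
\begin{proof}
Let $\check F$ be the block of $F-\mathbb{E}_n$ formed by the rows $4,\dots,9$ and the columns $1,\dots,4$. Set
\[
W(F):=H(\check F)-\inf H+|F|^p+\frac1{\det F}\qquad\text{if }\det F>0,
\]
and $W(F):=+\infty$ otherwise. Test maps of finite energy lie in $W^{1,p}$ with $p>n$, so the determinant is a null Lagrangian for them. The function which equals $1/t$ for $t>0$ and $+\infty$ for $t\leq0$ is convex. Thus $W^{1,1}$-quasiconvexity follows as in Theorem~\ref{Thm:main}.

Let $y_j(x)$ be obtained by adding $j^{-1}v_*(jx)$ to the components $4,\dots,9$ of $x$. Since $v_*$ is continuous and depends only on $x_1,x_2,x_3$, the map $y_j$ is a homeomorphism with $\det Dy_j=1$. The sequence converges to the identity uniformly and weakly in $W^{1,p}$. The mean of $|Dy_j|^p$ converges to a finite number that does not depend on $H$. If $L$ in Proposition~\ref{Prop:H} exceeds this number, then $\lim_jI(y_j)<I(\operatorname{id})$.
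\end{proof}

\begin{thebibliography}{99}

\bibitem{AF} E.~Acerbi, N.~Fusco, Semicontinuity problems in the calculus of variations. {\em Arch. Rational Mech. Anal.}~{\bf 86} (1984), 125--145.

\bibitem{AM} E.~Acerbi, G.~Mingione, Gradient estimates for a class of parabolic systems. {\em Duke Math. J.}~{\bf 136} (2007), 285--320.

\bibitem{Ball77} J.M.~Ball, Convexity conditions and existence theorems in nonlinear elasticity. {\em Arch. Rational Mech. Anal.}~{\bf 63} (1977), 337--403.

\bibitem{Ball02} J.M.~Ball, Some open problems in elasticity. In: {\em Geometry, Mechanics, and Dynamics}, Springer, New York, 2002, 3--59.

\bibitem{BJ87} J.M.~Ball, R.D.~James, Fine phase mixtures as minimizers of energy. {\em Arch. Rational Mech. Anal.}~{\bf 100} (1987), 13--52.

\bibitem{BM} J.M.~Ball, F.~Murat, $W^{1,p}$-quasiconvexity and variational problems for multiple integrals. {\em J. Funct. Anal.}~{\bf 58} (1984), 225--253.

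\bibitem{BK} B.~Bene\v{s}ov\'a, M.~Kru\v{z}\'ik, Weak lower semicontinuity of integral functionals and applications. {\em SIAM Rev.}~{\bf 59} (2017), 703--766.

\bibitem{CP} L.A.~Caffarelli, I.~Peral, On $W^{1,p}$ estimates for elliptic equations in divergence form. {\em Comm. Pure Appl. Math.}~{\bf 51} (1998), 1--21.

\bibitem{CFKW} E.~Chiodaroli, E.~Feireisl, O.~Kreml, E.~Wiedemann, $\mathcal{A}$-free rigidity and applications to the compressible Euler system. {\em Ann. Mat. Pura Appl. (4)}~{\bf 196} (2017), 1557--1572.

\bibitem{Dac} B.~Dacorogna, {\em Direct Methods in the Calculus of Variations}. Second edition, Springer, New York, 2008.

\bibitem{FMa} I.~Fonseca, J.~Mal\'y, Relaxation of multiple integrals below the growth exponent. {\em Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire}~{\bf 14} (1997), 309--338.

\bibitem{GW} D.~Gallenm\"uller, E.~Wiedemann, On the selection of measure-valued solutions for the isentropic Euler system. {\em J. Differential Equations}~{\bf 271} (2021), 979--1006.

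\bibitem{JN} F.~John, L.~Nirenberg, On functions of bounded mean oscillation. {\em Comm. Pure Appl. Math.}~{\bf 14} (1961), 415--426.

\bibitem{Kri97} J.~Kristensen, Lower semicontinuity in Sobolev spaces below the growth exponent of the integrand. {\em Proc. Roy. Soc. Edinburgh Sect. A}~{\bf 127} (1997), 797--817.

\bibitem{Kri15} J.~Kristensen, A necessary and sufficient condition for lower semicontinuity. {\em Nonlinear Anal.}~{\bf 120} (2015), 43--56.

\bibitem{Man} J.-P.~Mandallena, Lower semicontinuity via $W^{1,q}$-quasiconvexity. {\em Bull. Sci. Math.}~{\bf 137} (2013), 602--616.

\bibitem{Mar} P.~Marcellini, On the definition and the lower semicontinuity of certain quasiconvex integrals. {\em Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire}~{\bf 3} (1986), 391--409.

\bibitem{Mor} C.B.~Morrey, Jr., Quasi-convexity and the lower semicontinuity of multiple integrals. {\em Pacific J. Math.}~{\bf 2} (1952), 25--53.

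\bibitem{Nec} J.~Ne\v{c}as, Example of an irregular solution to a nonlinear elliptic system with analytic coefficients and conditions for regularity. In: {\em Theory of Nonlinear Operators}, Akademie-Verlag, Berlin, 1977, 197--206.

\bibitem{Ped} P.~Pedregal, Jensen's inequality in the calculus of variations. {\em Differential Integral Equations}~{\bf 7} (1994), 57--72.

\bibitem{Sch} T.~Schmidt, Regularity of minimizers of $W^{1,p}$-quasiconvex integrals with $(p,q)$-growth. {\em Calc. Var. Partial Differential Equations}~{\bf 32} (2008), 1--24.

\bibitem{Sve} V.~\v{S}ver\'ak, On Tartar's conjecture. {\em Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire}~{\bf 10} (1993), 405--412.

\bibitem{SY} V.~\v{S}ver\'ak, X.~Yan, Non-Lipschitz minimizers of smooth uniformly convex functionals. {\em Proc. Natl. Acad. Sci. USA}~{\bf 99} (2002), 15269--15276.

\end{thebibliography}
\end{document}
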